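\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{ex}[prop]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\HH}{\mathcal H}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\even}{\mathrm{even}}

\title{Smooth hypersurfaces and infinite torsion\\ in the Lefschetz range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

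\begin{abstract}
We show that the integral Lefschetz property for Chow groups of smooth complex hypersurfaces fails by an infinite group, at a distance from the middle codimension which grows linearly with the dimension. For every odd $n\geq 17$ we construct a smooth Fano hypersurface of dimension $n$ with infinitely many $2$-torsion classes in $\CH^c$, where $c<n/2$ and $c\leq 2n/5+2$. The cycles come from an explicit unramified class. The same class gives smooth Fano hypersurfaces over $\Q$, of dimension $n$, with nonzero geometric unramified cohomology in degree about $\sqrt{2n}$.
\end{abstract}

\section{Introduction}

Let $X\subset \PP^{n+1}_{\C}$ be a smooth hypersurface. By the Lefschetz theorem, the group $H^{2c}(X,\Z)$ is generated by a power of the hyperplane class when $c<n/2$. Hartshorne \cite{Ha} asked whether Chow groups behave in the same way, so that $\CH^c(X)=\Z$ in this range (see also \cite[Question 1.18]{Li}). With rational coefficients this is part of the conjectures of Nori \cite{N} and Paranjape \cite{Pa}. Over non-closed fields torsion does occur, for instance in $\CH^2$ of an anisotropic Pfister quadric of dimension $6$ \cite{Ka}, but these cycles vanish over the algebraic closure.

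Unramified cohomology is a natural source of torsion cycles \cite{V}. For hypersurfaces it has been used through singular {\it reference varieties}. Following Colliot-Th\'el\`ene and Ojanguren \cite{CTO}, one takes a symbol on the base of a fibration, and one arranges that the fibres kill its residues. Pirutka \cite{Pi} made this procedure systematic for cubic surface bundles. With quadric bundles, it gives the stable irrationality of very general hypersurfaces of degree at least four \cite{Sch1,Ho,BBPZ}. In these works the unramified class lives on the singular degeneration, and it provides no class and no cycle on a smooth hypersurface.

Here we carry out this strategy on smooth hypersurfaces, with the ambient projective space in the role of the base. Our main result is the following (see Theorem \ref{main} for the precise values of $c$).

\begin{thm}\label{intro}
\begin{itemize}
\item[(i)] For every odd $n\geq 17$ there are a smooth hypersurface $X\subset\PP^{n+1}_\C$ of degree $9$ and an integer $c<n/2$ with $c\leq 2n/5+2$, such that $\CH^c(X)[2]$ is infinite.
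\item[(ii)] For every even $n\geq 8$ there are a smooth hypersurface $X\subset\PP^{n+1}_\C$ of degree $7$ and an integer $c<n/2$ with $c\leq 2n/5+1$, such that $\CH^c(X)[2]\neq 0$.
\end{itemize}
The image of $\CH^c(X)[2]$ in the Griffiths group is infinite in case (i), and nonzero in case (ii).
\end{thm}

Thus Chow groups in the Lefschetz range need not be finitely generated, even for Fano hypersurfaces. Moreover, the integral statement cannot be repaired by asking that $c<n/2-a$ for a constant $a$, nor by asking that $c<\lambda n$ with $\lambda>2/5$.

The basic hypersurfaces have an equation
$$
\sum_{j\ \odd}(\Lambda^jA)(g_j,g_j)+h\det A=0,
$$
where $A$ is a symmetric matrix of linear forms of size $m+1$. The class is the $m$-th Stiefel--Whitney class of $A$. For $A$ diagonal, this equation is close to those of Schreieder \cite{Sch1}. The point of taking $A$ general is that the loci where its rank drops have large codimension, a feature which Ottem and Rennemo \cite{OR} used to construct smooth Fano varieties with nontrivial Brauer group. In our case the hypersurface remains smooth up to dimension about $m^2/2$. We obtain, for every $n\geq 6$, a smooth Fano hypersurface $X$ of dimension $n$, defined over $\Q$, with
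$$
H^m_{nr}(\C(X)/\C,\Z/2)\neq 0\quad\mbox{for some } 3\leq m\leq \sqrt{2n}+2
$$
(see Theorem \ref{nr} and Example \ref{fano}). In particular, for motivic cohomology with finite coefficients there is no Lefschetz range linear in $n$ (Corollary \ref{mot}).

All the cycles we construct are torsion, and all our hypersurfaces are special. We prove nothing about the conjecture with rational coefficients, or about very general hypersurfaces.

Section \ref{sstrategy} introduces the equations and the unramified class. Section \ref{ssing} treats smoothness and gives the examples with nonzero unramified cohomology. In section \ref{slocal} we pass from unramified classes to cycles and we prove Theorem \ref{intro}.

\subsubsection*{Notations and reminders.}
The letter $k$ stands for an algebraically closed subfield of $\C$. We put $\Ch^*(V)=\CH^*(V)/2$. These groups do not change under extensions of algebraically closed fields of characteristic zero \cite{Le}.

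\paragraph{Quadratic forms.} Let $K$ be a field of characteristic different from $2$ in which $-1$ is a square. For a nondegenerate symmetric bilinear form $b\simeq\langle a_0,\ldots,a_r\rangle$ over $K$ we put
$$
w(b)=(a_1/a_0,\ldots,a_r/a_0)\in H^r(K,\Z/2).
$$
As $(a,a)=0$, this equals $\sum_i(a_0,\ldots,\widehat{a_i},\ldots,a_r)$, which is the $r$-th Stiefel--Whitney class of $b$. So it is independent of the diagonalization \cite[\S 3]{Mi}. By the first expression, $w(\lambda b)=w(b)$ for $\lambda\in K^*$. If a Pfister form $\langle1,t_1\rangle\otimes\cdots\otimes\langle 1,t_r\rangle$ is isotropic, then $(t_1,\ldots,t_r)=0$ (see \cite{EKM}).

\paragraph{Unramified cohomology.} Let $\HH^m$ be the Zariski sheaf associated with $H^m_{\acute{e}t}(-,\Z/2)$. The group $H^0(V,\HH^m)$ is contravariant for all morphisms. For $V$ smooth and integral, it is the subgroup of $H^m(k(V),\Z/2)$ of classes with zero residue at all codimension one points of $V$ \cite{BO}. If $V$ is also projective, it equals $H^m_{nr}(k(V)/k,\Z/2)$ \cite{CT}.

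\paragraph{Motivic cohomology.} For $V$ smooth over $k$ we write $H^{p,q}(V)=H^p(V,\Z(q))$, and similarly with coefficients $\Z/2$. One has $H^{2q,q}(V)=\CH^q(V)$ and $H^{1,1}(V)=\mathcal O(V)^*$. By Voevodsky's theorem \cite{Vo}, the complex $\Z/2(q)$ is the truncation in degrees $\leq q$ of the derived direct image of $\mu_2^{\otimes q}$ from the \'etale to the Zariski site. This gives an exact sequence
\begin{multline}\label{tau}
H^m_{\acute{e}t}(V,\Z/2)\to H^0(V,\HH^m)\stackrel{\delta}{\to}H^{m+1,m-1}(V,\Z/2)\\ \to H^{m+1,m}(V,\Z/2).
\end{multline}
We will also use the Bockstein sequence
\begin{equation}\label{bock}
H^{5,3}(V)/2\to H^{5,3}(V,\Z/2)\stackrel{\beta}{\to}\CH^3(V)[2].
\end{equation}
Both are functorial in $V$. For a smooth divisor $i:E\subset V$ there is the localization sequence \cite{Bl}
\begin{equation}\label{loc}
H^{p-2,q-1}(E)\stackrel{i_*}{\to} H^{p,q}(V)\to H^{p,q}(V\setminus E)\stackrel{\partial}{\to}H^{p-1,q-1}(E).
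\end{equation}
Viewed as a sequence of higher Chow groups, it is compatible with flat pullback. Motivic cohomology is $\A^1$-invariant, and $H^{p,q}(V\times\Gm)=H^{p,q}(V)\oplus H^{p-1,q-1}(V)$. Hence
\begin{equation}\label{torus}
H^{p,q}(\Gm^r\times\A^s)=0\quad\mbox{for }p>q.
\end{equation}

\paragraph{Linear schemes.} The class of {\it linear} schemes is the smallest class which contains the affine spaces, the complement of any linear closed subscheme of an affine space, and any scheme with a finite stratification by linear schemes. It is stable under products with $\A^1$ and $\Gm$. By \cite[Proposition 1]{T1}, if $T$ is linear, then for every $k$-variety $Y$ the exterior product is an isomorphism
\begin{equation}\label{kun}
\CH_*(Y)\otimes\CH_*(T)\stackrel{\sim}{\to}\CH_*(Y\times T).
\end{equation}

\section{The strategy for smooth hypersurfaces}\label{sstrategy}

\subsection{The equations}

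Fix $m\geq 3$ and let $W=k^{m+1}$, with basis $e_0,\ldots,e_m$. A symmetric bilinear form $b$ on a vector space induces forms $\Lambda^jb$ on its exterior powers:
$$
(\Lambda^jb)(v_1\wedge\cdots\wedge v_j,\,v'_1\wedge\cdots\wedge v'_j)=\det\big(b(v_r,v'_s)\big).
$$
We write $\Lambda^{\odd}b$ and $\Lambda^{\even}b$ for the orthogonal sums over odd and over even $j$. Consider the affine space
$$
M=\mathrm{Sym}^2W^{\vee}\oplus\Lambda^{\odd}W\oplus k,
$$
with points $(A,g,h)$, $g=(g_j)_{j\ \odd}$, and the polynomial
\begin{equation}\label{phi}
\Phi(A,g,h)=(\Lambda^{\odd}A)(g,g)+h\det A .
\end{equation}
It is irreducible: it has degree one in $h$, and the irreducible polynomial $\det A$ does not divide the first term. We split the hypersurface $\{\Phi=0\}$ into its singular locus $\Sigma$ and its smooth locus $U$.

Let $d\geq m+2$ be odd. We let $\Gm$ act on $M$ with weight $1$ on $A$, weight $(d-j)/2$ on $g_j$, and weight $d-m-1$ on $h$. These weights are positive, and $\Phi$ is homogeneous of weight $d$.

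\begin{defi}
A {\it datum} of degree $d$ on $\PP^{n+1}$ is a triple $P=(A,g,h)$ whose entries are forms in $x_0,\ldots,x_{n+1}$, with degrees equal to the weights above. We write $X_P\subset\PP^{n+1}$ for the zero scheme of the form $\Phi(P)$ of degree $d$.
\end{defi}

\subsection{Strategy}

The proof of Theorem \ref{intro} has four steps.
\begin{enumerate}
\item The class $w(A)$ can only ramify along $\det A=0$. On this divisor the equation $\Phi=0$ says that the Pfister form attached to the residue is isotropic. So $w(A)$ is unramified on the smooth locus of any $X_P$.
\item We bound the codimension of $\Sigma$ from below. For $m=4$ it is at least $10$, so that a general $X_P\subset\PP^9$ is smooth. The map $\beta\delta$ turns $w(A)$ into a $2$-torsion class $z\in\CH^3(X_P)$.
\item We specialize this eightfold so that it contains an affine quadric bundle $T$ as an open subset. We show that $T$ is linear and that $z$ specializes to a nonzero element of $\Ch^3(T)$. The K\"unneth formula for $T$ then shows that the exterior product with $z$ is injective modulo $2$.
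\item We transport cycles from a product of hypersurfaces to the hypersurface defined by the sum of their equations. Each eightfold adds $10$ to the dimension and $4$ to the codimension, which explains the ratio $2/5$.
\end{enumerate}

\subsection{The unramified class}

\begin{prop}\label{unram}
The class $\alpha=w(A)\in H^m(k(U),\Z/2)$ belongs to $H^0(U,\HH^m)$. Its pullbacks to $\Gm\times U$ by the action and by the projection coincide.
\end{prop}

\begin{proof}
Let $\xi$ be a codimension one point of $U$, with valuation $v$. It has codimension two in $M$. If $v(\det A)=0$, then $A$ can be diagonalized over $\mathcal O_{U,\xi}$ with unit entries, and the residue of $\alpha$ is zero.

Suppose that $v(\det A)>0$. Symmetric matrices of corank at least two form a subset of codimension three, so $A$ has corank one at $\xi$. Over $\mathcal O_{U,\xi}$ we can then write $A\simeq b\perp\langle f\rangle$, where $b=\langle a_0,\ldots,a_{m-1}\rangle$ has unit entries. We get $\alpha=w(b)\cup(f/a_0)$, with residue $v(f)\,w(\bar b)$. Here $\bar b$ is the nondegenerate form induced by $A$ on $\overline W=W_{\kappa(\xi)}/\ker A$.

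Let $\bar g$ be the image of $g$ in $\Lambda^{\odd}\overline W$. The subset of $M$ where $A$ has corank one and $\bar g=0$ has codimension $1+2^{m-1}>2$. Hence $\bar g\neq 0$ at $\xi$. In $\kappa(\xi)$ the equation $\Phi=0$ reads $(\Lambda^{\odd}\bar b)(\bar g,\bar g)=0$. So the form
$$
\Lambda^{\odd}\bar b\simeq \bar a_0\cdot\langle 1,\bar a_1/\bar a_0\rangle\otimes\cdots\otimes\langle 1,\bar a_{m-1}/\bar a_0\rangle
$$
is isotropic, and $w(\bar b)=0$.

The last assertion may be checked at the generic point, where it is the equality $w(\lambda A)=w(A)$.
\end{proof}

Let $P$ be a datum. By the chain rule, on each standard affine chart $P$ maps the smooth locus $X_P^{sm}$ of the hypersurface $X_P$ to $U$. On the overlaps these maps differ by the action of $\Gm$. So the pullbacks of $\alpha$ glue to a class
$$
\alpha_P\in H^0(X_P^{sm},\HH^m).
$$
At a generic point where $\det A\neq0$ it equals $w(A)$. For a family of data over a smooth base, the same construction gives a class on the open subset where the family of hypersurfaces is smooth over the base. It restricts to $\alpha_P$ on each fibre.

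\section{Singularities and first examples}\label{ssing}

Put $\sigma(m)=m(m+1)/2$ for $m\neq 5,6$, and $\sigma(m)=m(m+1)/2-1$ for $m=5,6$.

\begin{prop}\label{codim}
The codimension of $\Sigma$ in $M$ is at least $\sigma(m)$.
\end{prop}

\begin{proof}
Let $(A,g,h)\in\Sigma$. From $\partial\Phi/\partial h=0$ we see that $L=\ker A$ has dimension $j\geq 1$. Matrices of corank $j$ form a subset of codimension $j(j+1)/2$. This is enough if $j=m+1$, so we assume that $j\leq m$. We fix $A$ and count the conditions on $(g,h)$.

Write $W=\overline W\oplus L$, let $b$ be the restriction of $A$ to $\overline W$, and let $l_1,\ldots,l_j$ be a basis of $L$. Put $i=m-j$ and $\rho=2^i$. The forms $\Lambda^{\odd}b$ and $\Lambda^{\even}b$ are nondegenerate of rank $\rho$. Write
$$
g=\bar g+\sum_{r=1}^j u_r\wedge l_r+(\mbox{terms of degree}\geq 2\mbox{ in }L),
$$
with $\bar g\in\Lambda^{\odd}\overline W$ and $u_r\in\Lambda^{\even}\overline W$. The derivatives with respect to $g$ give $\bar g=0$. These are $\rho$ conditions. Next, for a symmetric form $C=(C_{rs})$ on $L$ we have
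$$
\Lambda^{\odd}(b\perp\varepsilon C)(g,g)=(\Lambda^{\odd}b)(\bar g,\bar g)+\varepsilon\sum_{r,s}C_{rs}\,(\Lambda^{\even}b)(u_r,u_s)+O(\varepsilon^2),
$$
while $\det(b\perp\varepsilon C)$ is a nonzero constant times $\varepsilon^j\det C$. If $j=1$, the vanishing of the derivative in $\varepsilon$ determines $h$. If $j\geq2$, it says that $u_1,\ldots,u_j$ span a totally isotropic subspace.

The $j$-tuples which span a totally isotropic subspace of dimension $s\leq\min(j,\rho/2)$ form a subset of codimension
$$
f(s)=(j-s)(\rho-s)+s(s+1)/2 .
$$
We have $f(s)-f(s+1)=j+\rho-3s-2>0$ whenever $s+1\leq\min(j,\rho/2)$. So the minimum is attained at the largest $s$, and it equals
$$
\gamma=\sum_{r=1}^j\min(r,\lceil\rho/2\rceil).
$$
For $j=1$ this formula gives $\gamma=1$, which agrees with the condition on $h$. The part of $\Sigma$ where $A$ has corank $j$ therefore has codimension at least
\begin{equation}\label{count}
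j(j+1)/2+2^i+\gamma .
\end{equation}

Since $\lceil\rho/2\rceil\geq i$, we have $\gamma\geq ij-i(i-1)/2$. Hence (\ref{count}) is at least $m(m+1)/2+2^i-i^2$. Now $2^i-i^2\geq0$, except for $i=3$ where it is $-1$. For $i=3$ the difference between (\ref{count}) and $m(m+1)/2$ is $\gamma-3j+2$. It is zero for $j=1$, and it is $j-4$ for $j\geq 4$. The remaining values $j=2,3$ correspond to $m=5,6$.
\end{proof}

\begin{ex}
Theorem \ref{intro} only uses the case $m=4$. For $j=1,2,3,4$ the sum (\ref{count}) is then $1+8+1$, $3+4+3$, $6+2+3$ and $10+1+4$.
\end{ex}

\begin{coro}\label{smooth}
If $n\leq\sigma(m)-2$, then for a general datum $P$ on $\PP^{n+1}$ the scheme $X_P$ is a smooth hypersurface.
\end{coro}

\begin{proof}
Let $\mathcal P$ be the vector space of data. For each standard chart, the evaluation map $\mathcal P\times\A^{n+1}\to M$ is smooth, because it is linear and surjective on $\mathcal P\times\{x\}$ for every $x$. The preimage of $\Sigma$ has codimension at least $n+2$, so it does not dominate $\mathcal P$. The preimage of $U$ is smooth, and we conclude by generic smoothness.
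\end{proof}

\begin{thm}\label{nr}
Let $3\leq m\leq n\leq\sigma(m)-2$ and let $d\geq m+2$ be odd. There is a smooth hypersurface $X\subset\PP^{n+1}_{\Q}$ of degree $d$ with
$$H^m_{nr}(\C(X)/\C,\Z/2)\neq0.$$
\end{thm}

\begin{proof}
We detect the class by specialization, as in \cite{Sch1}. Consider the data with integer coefficients which are congruent modulo $3$ to
$$
A=\mathrm{diag}(x_0,\ldots,x_m),\qquad g=x_0^{(d-1)/2}e_0,\qquad h=x_0^{d-m-2}x_{m+1}.
$$
They are Zariski dense in $\mathcal P$. By Corollary \ref{smooth}, we can choose one of them such that $X=X_P$ is smooth. It remains to see that $\alpha_P=w(A)$ is nonzero in $H^m(\C(X),\Z/2)$.

Suppose that it is zero. By spreading out and specializing, it is then zero over $K(X)$ for some number field $K$ containing $\sqrt{-1}$. Choose a prime of $K$ above $3$, with residue field $\kappa$. In the chart $x_0=1$ the reduction of $X$ is the smooth integral variety
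$$1+x_1\cdots x_{m+1}=0.$$
Its generic point defines a discrete valuation ring of $K(X)$, whose residue field is purely transcendental over $\kappa(x_1,\ldots,x_m)$. Over this ring, Gram--Schmidt orthogonalization gives $A\simeq\langle a_0,\ldots,a_m\rangle$, with units $a_i$ reducing to $1,x_1,\ldots,x_m$. Thus $w(A)$ specializes to the symbol $(x_1,\ldots,x_m)$. Taking successive residues shows that this symbol is nonzero, a contradiction.
\end{proof}

\begin{ex}\label{fano}
For $n=6,7,8$ we may take $m=4$ and $d=7$. For $n\geq 9$ we may take $m=\lceil\sqrt{2n}\,\rceil+1$, and for $d$ the odd integer among $m+2$ and $m+3$. In all these cases $d\leq n+1$, so that $X$ is a Fano variety.
\end{ex}

\begin{coro}\label{mot}
Let $X$ be as in Theorem \ref{nr}, with $m<n$. The restriction map
$$H^{m+1,m-1}(\PP^{n+1}_\C,\Z/2)\to H^{m+1,m-1}(X_\C,\Z/2)$$
is not surjective.
\end{coro}

\begin{proof}
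By the Lefschetz theorem, all classes in $H^m_{\acute{e}t}(X_\C,\Z/2)$ come from $\PP^{n+1}$, so they vanish at the generic point. By (\ref{tau}), the class $\delta(\alpha_P)$ is nonzero and its image in \'etale cohomology is zero. On the other hand, $H^{m+1,m-1}(\PP^{n+1}_\C,\Z/2)$ injects into $H^{m+1}_{\acute{e}t}(\PP^{n+1}_\C,\Z/2)$, which injects into $H^{m+1}_{\acute{e}t}(X_\C,\Z/2)$ since $m+1\leq n$.
\end{proof}

\section{Local computations and the main theorem}\label{slocal}

From now on $m=4$, and $d\geq 7$ is odd.

\subsection{An affine quadric bundle}

Let $B=\Gm^2\times\A^3$, with coordinates $a_1,a_2,y_1,y_2,y_3$, and put
$$
N=1+a_1y_1^2+a_2y_2^2+a_1a_2y_3^2 .
$$
With further coordinates $a_3\in\Gm$ and $y_4,u,v\in\A^1$, we define
\begin{align*}
D&=\{N=0\}\subset B,\\
Q&=\{N+a_3y_4^2=0\}\subset B\times\Gm\times\A^1,\\
T&=\{N+a_3y_4^2=uv\}\subset B\times\Gm\times\A^3 .
\end{align*}
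These are bundles of smooth affine quadrics over $\Gm^2$, $\Gm^3$ and $\Gm^3$. We will use the following decompositions into a smooth divisor and its complement:
\begin{equation}\label{decQ}
E:=\{y_4=0\}=D\times\Gm\subset Q,\qquad Q\setminus E\simeq(B\setminus D)\times\Gm,
\end{equation}
\begin{equation}\label{decT}
\{u=0\}=Q\times\A^1\subset T,\qquad T\setminus\{u=0\}\simeq\Gm^4\times\A^4 .
\end{equation}
The two isomorphisms are obtained by eliminating $a_3$ and $v$ respectively.

The variety $T$ is an open subset of $X_{P_0}\subset\PP^9$, for the datum $P_0$ given by
\begin{gather*}
A=\mathrm{diag}(x_0,\ldots,x_4),\qquad g_1=x_0^{(d-3)/2}(x_0e_0+x_5e_1+x_6e_2+x_8e_3),\\
g_3=x_0^{(d-5)/2}x_7\,e_0\wedge e_1\wedge e_2,\qquad g_5=0,\qquad h=x_0^{d-6}x_9 .
\end{gather*}
Indeed, in the chart $x_0=1$ we have
$$
\Phi(P_0)=1+x_1x_5^2+x_2x_6^2+x_1x_2x_7^2+x_3x_8^2+x_1x_2x_3x_4x_9 ,
$$
and where $x_1x_2x_3\neq 0$ we set $a_i=x_i$, $y_i=x_{4+i}$, $u=x_4$ and $v=-x_1x_2x_3x_9$. The restriction of $\alpha_{P_0}$ to $T$ is
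$$
\alpha_T=(a_1,a_2,a_3,u)\in H^0(T,\HH^4).
$$
It is nonzero by (\ref{decT}).

\begin{lemma}\label{linear}
The scheme $T$ is linear.
\end{lemma}

\begin{proof}
Write $N=R+a_2S$, where $R=1+a_1y_1^2$ and $S=y_2^2+a_1y_3^2$ are functions on $\Gm\times\A^3$. The set $\{S=0\}$ is the disjoint union of $\Gm\times\A^1$, where $y_2=y_3=0$, and of $\Gm^2\times\A^1$, where $y_2y_3\neq0$. The set $\{R=0\}$ is isomorphic to $\Gm\times\A^2$, with coordinates $y_1$ and $y_2\pm y_3/y_1$, and on it $S$ is the product of the last two coordinates.

Hence $\{S=0\}$, $\{R=0,\,S\neq 0\}$ and $\{R=S=0\}$ are linear. So is $\{RS\neq0\}$, since its complement in $\A^4$ is the disjoint union of $\{a_1=0\}$ and of the first two of these sets. It follows that
$$
D=\{RS\neq 0\}\sqcup\big(\{R=S=0\}\times\Gm\big)
$$
is linear. The scheme $B\setminus D$ is the complement of $\{a_1a_2=0\}\sqcup D$ in $\A^5$, so it is linear too. We conclude by (\ref{decQ}) and (\ref{decT}).
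\end{proof}

\begin{lemma}\label{Q}
The group $\CH^2(Q)$ is killed by $2$, and $H^{3,2}(Q)/2=0$.
\end{lemma}

\begin{proof}
Over $\C$ the map $E\to\Gm^3$ is a fibre bundle, whose fibre has the homotopy type of a $2$-sphere. Hence $H^1_{\acute{e}t}(E,\Z/2)$ is generated by the classes of $a_1,a_2,a_3$. The Kummer sequence then shows that
\begin{equation}\label{kummer}
\Pic(E)[2]=0,\qquad \mathcal O(E)^*/2\mbox{ is generated by }a_1,a_2,a_3 .
\end{equation}
Let $i:E\to Q$ and $j:D\to B$ be the inclusions. The projection $p:Q\to B$ is flat, being a double cover of $B\times\Gm$ followed by a projection, and $p^*D=2E$ as divisors. We identify $\Pic(D)$ with $\Pic(E)$ by pullback.

As $Q\setminus E$ is open in an affine space, $i_*:\Pic(E)\to\CH^2(Q)$ is surjective. For $\xi\in\Pic(D)$ we have $2i_*\xi=p^*j_*\xi$, and this is zero because $\CH^2(B)=0$. This proves the first assertion.

Let $\eta\in H^{3,2}(Q)$. Since $\Pic(B\setminus D)=0$, it follows from (\ref{decQ}) that the restriction of $\eta$ to $Q\setminus E$ is $p^*\eta'$ for some $\eta'\in H^{3,2}(B\setminus D)$. By compatibility of (\ref{loc}) with flat pullback,
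$$
0=\partial(p^*\eta')=2\,\partial\eta'\quad\mbox{in }\Pic(E).
$$
So $\partial\eta'=0$ by (\ref{kummer}). Then $\eta'$ comes from $H^{3,2}(B)$, which is zero by (\ref{torus}). Consequently $\eta=i_*e$ for some $e\in\mathcal O(E)^*$. The functions $a_r$ are units on $Q$, and $E$ is a principal divisor, so the projection formula gives $i_*(a_r|_E)=a_r\cdot[E]=0$. By (\ref{kummer}), $\eta$ is divisible by $2$.
\end{proof}

\begin{prop}\label{test}
Let $z_T=\beta\delta(\alpha_T)\in\CH^3(T)$. For every smooth $k$-variety $Y$ and every $a$, the map
$$
\Ch^a(Y)\to\Ch^{a+3}(Y\times T),\qquad \xi\mapsto \xi\times z_T,
$$
is injective.
\end{prop}

\begin{proof}
By (\ref{loc}), (\ref{torus}) and (\ref{decT}), the groups $\CH^3(T)$ and $H^{5,3}(T)$ are quotients of $\CH^2(Q)$ and $H^{3,2}(Q)$. So $\CH^3(T)$ is killed by $2$, and the map $\beta$ in (\ref{bock}) is injective for $T$.

The fibres of the bundle $T\to\Gm^3$ have the homotopy type of a $5$-sphere. Therefore $H^4_{\acute{e}t}(T,\Z/2)=H^4_{\acute{e}t}(\Gm^3,\Z/2)=0$, and the map $\delta$ in (\ref{tau}) is injective as well.

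It follows that $z_T$ is a nonzero element of $\CH^3(T)=\Ch^3(T)$. By Lemma \ref{linear} and (\ref{kun}), we have $\Ch^*(Y\times T)=\Ch^*(Y)\otimes_{\Z/2}\Ch^*(T)$, and the result follows.
\end{proof}

\begin{rema}
The generic fibre of $Q\to\Gm^3$ is an open subset of the quadric of the Pfister neighbor $\langle1,a_1,a_2,a_1a_2,a_3\rangle$. The class $z_T$ is modelled on the torsion cycle of codimension two on this quadric \cite{Ka}.
\end{rema}

\subsection{Exterior products}

Injectivity theorems for exterior products were proved by Schoen \cite{Sc} for torsion points of elliptic curves, and by Schreieder \cite{Sch2} for the canonical class of an Enriques surface. We follow their idea of degenerating one factor while the other stays fixed. The next statement provides such a multiplier on a hypersurface, below the middle codimension.

\begin{thm}\label{ext}
Let $Y$ be a smooth projective complex variety and let $d\geq 7$ be odd. There are a smooth hypersurface $X\subset\PP^9_\C$ of degree $d$ and a class $z\in\CH^3(X)[2]$ such that
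$$
\Ch^a(Y)\to\Ch^{a+3}(Y\times X),\qquad \xi\mapsto \xi\times z,
$$
is injective for all $a$.
\end{thm}

\begin{proof}
Choose a countable algebraically closed field $k\subset\C$ and a model $Y_0$ of $Y$ over $k$. Then $\Ch^a(Y)=\Ch^a(Y_0)$. As $\sigma(4)=10$, Corollary \ref{smooth} gives a datum $P_1$ on $\PP^9_k$ with $X_{P_1}$ smooth. The data $(1-t)P_0+tP_1$ define a family $\mathcal X\subset\PP^9\times\A^1$. Let $\mathcal V\subset\mathcal X$ be the open subset where $\mathcal X\to\A^1$ is smooth. It contains the whole generic fibre, and it contains the open subset $T$ of the fibre at $t=0$.

Let $\alpha_{\mathcal V}\in H^0(\mathcal V,\HH^4)$ be the class constructed after Proposition \ref{unram}, and put
$$\zeta=\beta\delta(\alpha_{\mathcal V})\in\CH^3(\mathcal V)[2].$$
By functoriality, $\zeta|_T=z_T$. Fix a $k$-embedding $\overline{k(t)}\subset\C$. Let $X$ be the base change to $\C$ of the generic fibre, and let $z$ be the pullback of $\zeta$ to $X$.

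Let $\xi\in\Ch^a(Y_0)$ be such that $\xi\times z=0$ in $\Ch^{a+3}(Y\times X)$. This equality already holds over $\overline{k(t)}$, hence over a finite extension of $k(t)$. Let $\Gamma$ be the normalization of $\A^1$ in this extension, and let $o\in \Gamma$ be a point above $0$. On the smooth variety $Y_0\times(\mathcal V\times_{\A^1}\Gamma)$, the class of $\xi\times\zeta$ modulo $2$ is then supported on finitely many closed fibres over $\Gamma$. These fibres are disjoint and have trivial normal bundle, so the restriction of this class to the fibre over $o$ is zero. Restricting further, we get $\xi\times z_T=0$ in $\Ch^{a+3}(Y_0\times T)$. By Proposition \ref{test}, $\xi=0$.
\end{proof}

\subsection{Sums of equations}

For $1\leq i\leq s$, let $X_i=\{F_i=0\}\subset\Pi_i$ be smooth complex hypersurfaces of positive dimension and of the same odd degree $d$, in projective spaces $\Pi_i$ with disjoint sets of variables. The hypersurface
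$$
X=\{F_1+\cdots+F_s=0\},
$$
in the projective space $\Pi$ on all the variables, is smooth.

\begin{defi}
A class in $\Ch^*(X_1\times\cdots\times X_s)$ is {\it primitive} if, for each $i$, its pushforward to $X_1\times\cdots\times\Pi_i\times\cdots\times X_s$ is zero.
\end{defi}

The geometry behind the next proposition goes back to Shioda and Katsura \cite{SK}.

\begin{prop}\label{join}
There is a homomorphism
$$
\varphi:\CH^a(X_1\times\cdots\times X_s)\to\CH^{a+s-1}(X)
$$
whose reduction modulo $2$ is injective on primitive classes.
\end{prop}

\begin{proof}
Assume first that $s=2$. The blow-up $\widetilde\Pi$ of $\Pi$ along $\Pi_1\sqcup\Pi_2$ is a $\PP^1$-bundle over $\Pi_1\times\Pi_2$. Its fibre over $([x],[y])$ is the line of points $[\lambda x:\mu y]$. As $X$ meets $\Pi_i$ transversally along $X_i$, its preimage
$$
\widetilde X=\{\lambda^dF_1(x)+\mu^dF_2(y)=0\}\subset\widetilde\Pi
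$$
is the blow-up $\pi:\widetilde X\to X$ along $X_1\sqcup X_2$. The exceptional divisors are $E_1=\{\mu=0\}=X_1\times\Pi_2$ and $E_2=\{\lambda=0\}=\Pi_1\times X_2$.

Let $p:J\to X_1\times X_2$ be the restriction of the $\PP^1$-bundle. Then $\iota:J\to\widetilde X$ is a smooth divisor, which meets each $E_i$ transversally along $X_1\times X_2$. The divisor of $F_1(x)$ on $\widetilde X$ is $J+dE_1$, and it is pulled back from $\Pi_1$. Hence the normal bundle of $J$ has degree $-d$ on the fibres of $p$. For a class $\xi$ on $X_1\times X_2$ we put
$$
\tilde\xi=\iota_*p^*\xi,\qquad \varphi(\xi)=\pi_*\tilde\xi .
$$
The self-intersection formula gives
\begin{equation}\label{inverse}
p_*\iota^*\tilde\xi=-d\,\xi .
\end{equation}

We now work modulo $2$, and we assume that $\xi$ is primitive. The restriction of $\tilde\xi$ to $E_i$ is the pushforward of $\xi$ to $E_i$, so it is zero. Let $h_i$ be the tautological class of the projective bundle $\pi_i:E_i\to X_i$, and let $c_i$ be the codimension of $X_i$ in $X$. By the blow-up formula \cite[\S 6.7]{F}, the class $\tilde\xi-\pi^*\varphi(\xi)$ is the sum over $i=1,2$ of the pushforwards of classes $\sum_{r=0}^{c_i-2}h_i^r\,\pi_i^*\eta_{i,r}$ on $E_i$. Restricting to $E_i$ we get
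$$
\pi_i^*\big(\varphi(\xi)|_{X_i}\big)-\sum_{r=0}^{c_i-2}h_i^{r+1}\,\pi_i^*\eta_{i,r}=0 .
$$
By the projective bundle formula, all $\eta_{i,r}$ vanish. Thus $\tilde\xi=\pi^*\varphi(\xi)$. Since $d$ is odd, (\ref{inverse}) shows that $\varphi(\xi)=0$ implies $\xi=0$. Moreover, the pushforward of $\varphi(\xi)$ to $\Pi$ is zero: it is obtained from the pushforward of $\xi$ to $\Pi_1\times\Pi_2$ by applying the correspondence $\widetilde\Pi$.

All of this remains valid after taking the product with a smooth projective variety $V$, and the resulting map $\varphi$ commutes with pushforward in $V$. For $s>2$ we take $V=X_3\times\cdots\times X_s$. We obtain an injection of the primitive classes on $X_1\times\cdots\times X_s$ into the primitive classes on $\{F_1+F_2=0\}\times V$, and we conclude by induction.
\end{proof}

The following lemma serves to fill in the intermediate dimensions.

\begin{lemma}\label{cone}
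Let $X=\{F=0\}\subset\PP^{n+1}_\C$ be smooth of degree $d\geq 2$, and let $X'=\{F+u^d-v^d=0\}\subset\PP^{n+3}_\C$. Then $X'$ is smooth and $\CH^c(X)$ is a direct summand of $\CH^{c+1}(X')$.
\end{lemma}

\begin{proof}
Smoothness is clear. For $\omega^d=1$, the section of $X'$ by the hyperplane $u=\omega v$ is a cone over $X$, with vertex $o_\omega$. Blowing up the vertex gives a $\PP^1$-bundle $p_\omega:C_\omega\to X$ with a morphism $f_\omega:C_\omega\to X'$. Let $Z\subset X$ be a subvariety and let $\omega\neq1$. The cycle $f_{1*}p_1^*[Z]$ is the cone over $Z$ with vertex $o_1$. This cone does not contain $o_\omega$, and its scheme-theoretic intersection with the hyperplane $u=\omega v$ is $Z$. Hence $p_{\omega*}f_\omega^*$ is a left inverse of $f_{1*}p_1^*$.
\end{proof}

\subsection{Torsion in the Lefschetz range}

We need one more ingredient. Extending work of Schoen and of Totaro \cite{T2}, Diaz \cite[Theorem 1.1]{D} proved that, for three very general complex elliptic curves $G_1,G_2,G_3$, the group $\CH^2(G_1\times G_2\times G_3)/\ell$ is infinite for every prime $\ell$.

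\begin{thm}\label{main}
Let $r\geq1$ and $j\geq0$ be integers, and let $d\geq 7$ be odd.
\begin{itemize}
\item[(i)] Assume that $3$ divides $d$. There is a smooth complex hypersurface $X$ of degree $d$ and dimension $n=10r+2j+7$ such that, for $c=4r+j+4$, the image of $\CH^c(X)[2]$ in $\Ch^c(X)$ is infinite.
\item[(ii)] There is a smooth complex hypersurface $X$ of degree $d$ and dimension $n=10r+2j-2$ such that, for $c=4r+j-1$, the image of $\CH^c(X)[2]$ in $\Ch^c(X)$ is nonzero.
\end{itemize}
\end{thm}

\begin{proof}
By Lemma \ref{cone} we may assume that $j=0$.

(i) Embed the elliptic curves $G_i$ as plane cubics. Let $C_i\subset\PP^2$ be the preimage of $G_i$ under a general endomorphism of $\PP^2$ given by forms of degree $d/3$. Then $C_i$ is a smooth plane curve of degree $d$, and $C_i\to G_i$ has odd degree $(d/3)^2$. Put $Y=C_1\times C_2\times C_3$. By the projection formula, $\Ch^2(G_1\times G_2\times G_3)$ injects into $\Ch^2(Y)$, so the latter group is infinite.

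The Chow groups modulo $2$ of a smooth projective complex surface are finite. So are those of $C_i\times C_{i'}\times\PP^2$. Hence the subgroup $H\subset\Ch^2(Y)$ of primitive classes has finite index, and it is infinite.

We apply Theorem \ref{ext} successively to $Y$, to $Y\times X_1$, and so on. This gives smooth hypersurfaces $X_1,\ldots,X_r\subset\PP^9$ of degree $d$ and classes $z_i\in\CH^3(X_i)[2]$, such that the map
$$
\psi:\Ch^2(Y)\to\CH^{3r+2}(Y\times X_1\times\cdots\times X_r)[2],\qquad \xi\mapsto\xi\times z_1\times\cdots\times z_r,
$$
is still injective after reduction modulo $2$. The pushforward of $z_i$ to $\PP^9$ is zero, because $\CH^*(\PP^9)$ has no torsion. Therefore the classes in $\psi(H)$ are primitive modulo $2$.

Let $X$ be defined by the sum of the equations of $C_1,C_2,C_3,X_1,\ldots,X_r$. There are $10r+9$ variables, so $X$ has dimension $10r+7$. By Proposition \ref{join} with $s=r+3$, the group $\varphi\psi(H)\subset\CH^{4r+4}(X)[2]$ has infinite image in $\Ch^{4r+4}(X)$.

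(ii) We argue in the same way, starting with a point in place of $Y$. The $2$-torsion class $z_1\times\cdots\times z_r$ is nonzero and primitive modulo $2$. Proposition \ref{join} with $s=r$ sends it to a $2$-torsion class of codimension $4r-1$, nonzero modulo $2$, on a smooth hypersurface in $10r$ variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro}]
An odd integer $n\geq17$ can be written as $10r+2j+7$ with $r\geq 1$ and $0\leq j\leq4$. For $c=4r+j+4$ we have $n-2c=2r-1>0$ and $c-2n/5=(j+6)/5\leq2$. An even integer $n\geq 8$ can be written as $10r+2j-2$ with $r\geq1$ and $0\leq j\leq 4$. For $c=4r+j-1$ we have $n-2c=2r>0$ and $c-2n/5=(j-1)/5<1$. We apply Theorem \ref{main}, with $d=9$ in the first case and $d=7$ in the second.

The integral cohomology of a smooth hypersurface has no torsion, so torsion cycles on it are homologically trivial. Algebraically trivial cycles form a divisible group, so they vanish in $\Ch^c(X)$. This gives the assertion on Griffiths groups.
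\end{proof}

\begin{ex}
For $r=1$ and $j=0$ we obtain a smooth hypersurface of degree $9$ in $\PP^{18}_\C$ with $\CH^8(X)[2]$ infinite. Its equation is the sum of three ternary forms and of a form $\Phi(A,g,h)$ in ten further variables, where $A$ is a symmetric $5\times5$ matrix of linear forms.
\end{ex}

\begin{rema}
We do not know whether $2/5$ can be replaced by a smaller constant. Corollary \ref{mot} gives classes of weight about $\sqrt{2n}$, but for large $n$ they lie in higher Chow groups.
\end{rema}

\begin{thebibliography}{BBPZ}
\footnotesize

\bibitem[Bl]{Bl} S. Bloch, \emph{The moving lemma for higher Chow groups}, J. Algebraic Geom. 3 (1994).

\bibitem[BO]{BO} S. Bloch, A. Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann. Sci. \'Ec. Norm. Sup\'er. 7 (1974).

\bibitem[BBPZ]{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka, Z. Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

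\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, \emph{Birational invariants, purity and the Gersten conjecture}, Proc. Sympos. Pure Math. 58.1 (1995).

\bibitem[CTO]{CTO} J.-L. Colliot-Th\'el\`ene, M. Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. 97 (1989).

\bibitem[D]{D} H. A. Diaz, \emph{Non-divisible cycles on products of very general Abelian varieties}, J. Algebraic Geom. 30 (2021), arXiv:1806.09195.

\bibitem[EKM]{EKM} R. Elman, N. Karpenko, A. Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, AMS Colloq. Publ. 56, 2008.

\bibitem[F]{F} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Ha]{Ha} R. Hartshorne, \emph{Equivalence relations on algebraic cycles and subvarieties of small codimension}, Proc. Sympos. Pure Math. 29 (1975).

\bibitem[Ho]{Ho} J. Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

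\bibitem[Ka]{Ka} N. Karpenko, \emph{Algebro-geometric invariants of quadratic forms}, Leningrad Math. J. 2 (1991).

\bibitem[Le]{Le} F. Lecomte, \emph{Rigidit\'e des groupes de Chow}, Duke Math. J. 53 (1986).

\bibitem[Li]{Li} D. Litt, \emph{Non-Abelian Lefschetz hyperplane theorems}, arXiv:1601.07914.

\bibitem[Mi]{Mi} J. Milnor, \emph{Algebraic $K$-theory and quadratic forms}, Invent. Math. 9 (1970).

\bibitem[N]{N} M. Nori, \emph{Algebraic cycles and Hodge theoretic connectivity}, Invent. Math. 111 (1993).

\bibitem[OR]{OR} J. C. Ottem, J. V. Rennemo, \emph{Fano varieties with torsion in the third cohomology group}, J. Reine Angew. Math. (2024).

\bibitem[Pa]{Pa} K. Paranjape, \emph{Cohomological and cycle-theoretic connectivity}, Ann. of Math. 139 (1994).

\bibitem[Pi]{Pi} A. Pirutka, \emph{Cubic surface bundles and the Brauer group}, arXiv preprint, 2023.

\bibitem[Sc]{Sc} C. Schoen, \emph{On certain exterior product maps of Chow groups}, Math. Res. Lett. 7 (2000).

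\bibitem[Sch1]{Sch1} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. 32 (2019).

\bibitem[Sch2]{Sch2} S. Schreieder, \emph{Infinite torsion in Griffiths groups}, J. Eur. Math. Soc. (2025).

\bibitem[SK]{SK} T. Shioda, T. Katsura, \emph{On Fermat varieties}, T\^ohoku Math. J. 31 (1979).

\bibitem[T1]{T1} B. Totaro, \emph{Chow groups, Chow cohomology, and linear varieties}, Forum Math. Sigma 2 (2014).

\bibitem[T2]{T2} B. Totaro, \emph{Complex varieties with infinite Chow groups modulo 2}, Ann. of Math. 183 (2016).

\bibitem[Vo]{Vo} V. Voevodsky, \emph{Motivic cohomology with $\Z/2$-coefficients}, Publ. Math. IH\'ES 98 (2003).

\bibitem[V]{V} C. Voisin, \emph{Degree 4 unramified cohomology with finite coefficients and torsion codimension 3 cycles}, in Geometry and arithmetic, Eur. Math. Soc., 2012.

\end{thebibliography}

\end{document}
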